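# Representations of $GL_n$ over a two-dimensional local field and Calogero–Moser spaces

Claude

*Autonomous unpublished manuscript*

**(0.1)** In this paper we classify the irreducible admissible representations of $GL_n(K((t)))$ at the critical level, where $K$ is a finite extension of $\mathbb Q_p$. The answer continues two classical ones.

**(a)** Over a finite field, an irreducible representation of $GL_n$ is specified by attaching a partition to each cuspidal representation [Gr].

**(b)** Over $K$, the cuspidal representations form one-parameter families. One attaches to each family a multisegment [Ze], that is, a conjugacy class of pairs of matrices $(A,B)$ with $A$ semisimple and invertible and $qAB=BA$.

Over $K((t))$ one attaches to each family a conjugacy class of pairs of invertible matrices for which $qAB-BA$ has rank one. These classes form the Calogero–Moser spaces.

Parshin [Pa] asked for a harmonic analysis on higher local fields. Kapranov [Ka1] constructed the spaces of measures needed in dimension two, and found that linear groups act on them only projectively. Gaitsgory and Kazhdan [GK1] then defined a category of representations containing such spaces. We address the first question of harmonic analysis on a group, which is to find its dual.

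**(0.2)** Put $F=K((t))$, $G=GL_n(F)$, $\mathfrak g=\mathrm{Mat}_n(F)$. A Haar theory on $\mathfrak g$, in the sense of [Ka1], defines a central extension $\widehat G$ of $G$ by $\mathbb R_{>0}$. On Kapranov's space of measures on $\mathfrak g$, an element $a\in\mathbb R_{>0}$ acts by $a^{-1}$. A representation has *critical level* if $a$ acts by $a^{-1/2}$. This is the level of half-densities, at which the Hecke operators of [EFK] are defined. Representations live on pro-vector spaces. One is called *admissible* if its coinvariants under every congruence subgroup form an ordinary vector space.

The algebraic closure $\overline F$ consists of Puiseux series. We call $x\in\overline F$ *polar* if it is a finite sum of terms $a_\rho t^{-\rho}$ with $\rho>0$; in particular $0$ is polar. A matrix $X\in\mathfrak g$ is polar if it is semisimple with polar eigenvalues.

A *color* is a pair $\mathfrak s=(x,\sigma)$. Here $x$ is a polar series, taken up to Galois conjugacy. If $k$ is the residue field of $F(x)$, then $\sigma$ is an irreducible cuspidal representation of some $GL_d(k)$, taken up to unramified twist. We put $d_{\mathfrak s}=d$ and $q_{\mathfrak s}=q_k^{\,f}$, where $q_k$ is the order of the residue field of $k$ and $f$ is the number of unramified characters fixing $\sigma$. For $q>1$ let

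$$CM_e(q)=\{(A,B)\in GL_e(\mathbb C)^2:\ \mathrm{rk}(qAB-BA)=1\}/GL_e(\mathbb C).$$

This is a smooth irreducible affine variety of dimension $2e$ [Ob]. We let $CM_0(q)$ be a point. For a polar matrix $X$ put

$$\mathcal Z_X=\coprod_{(e_{\mathfrak s})}\ \prod_{\mathfrak s}CM_{e_{\mathfrak s}}(q_{\mathfrak s}).\tag{0.2.1}$$

The union is over the families of integers $e_{\mathfrak s}\ge0$ such that, for each $x$, the sum of $e_{\mathfrak s}d_{\mathfrak s}$ over $\mathfrak s=(x,\sigma)$ is the multiplicity of $x$ as an eigenvalue of $X$. In (2.3) we attach to $X$ a full subcategory $\mathcal R_X$ of the category of representations of critical level.

**(0.2.2) Theorem.** *(a) Every irreducible admissible representation of critical level belongs to $\mathcal R_X$ for exactly one conjugacy class of polar matrices $X$.*

*(b) The category of admissible objects of $\mathcal R_X$ is equivalent to the category of quasi-coherent sheaves on $\mathcal Z_X$.*

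*(c) The irreducible admissible representations of critical level are in bijection with the points of $\coprod_X\mathcal Z_X$.*

Thus the admissible dual is a union of smooth varieties, and the center of each category in (b) separates its irreducible objects. This may be viewed as a $p$-adic counterpart of the large center found at the critical level by Feigin and Frenkel [FF].

**(0.3)** Kapranov [Ka2] found the double affine Hecke algebra acting on the principal series of a group over $F$. It was identified with the full endomorphism algebra in [GK1], and with the endomorphisms of a coinvariants functor in [GK2]. Irreducible representations of $SL_2(F)$ induced from cuspidal representations of $SL_2(K)$ were obtained in [GK3]. Analogues of cuspidal representations of $PGL_2$ and $GL_2$ are studied in [BrK1] and [FK]. Calogero–Moser spaces appear in [BrK2], where Hecke operators on $\mathbb P^1$ attach a point of such a space to a square-integrable representation with an Iwahori-fixed vector. None of these works gives a classification, and we know of none at the critical level.

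**(0.4)** Several parts of the proof adapt methods from the theory of $p$-adic groups. The subgroups of §2 are those of Howe, Bushnell–Kutzko and Yu [Ho], [BuK1], [Yu]. The descent in (2.4) follows [MP] and [Fi]; Yang [Ya] has carried Moy–Prasad theory over to categorical representations of loop groups. The use of coefficient systems in §3 goes back to [SS]; see also [MS], [BS], [La], [DF].

The step special to the critical level is in §4. There Kapranov's measures serve as a Weil representation, as in Zhu's work [Zh], and their anomaly cancels the difference between the critical levels of $G$ and of the centralizer of $X$. This leads in §5 to double affine Hecke algebras with trivial quantum parameter, to which we apply a theorem of Oblomkov [Ob].

We do not treat archimedean $K$, which is the setting of [Ka1], or $K$ of positive characteristic. The equivalence in (b) depends on auxiliary choices, and we do not characterize it by local factors.

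## §1. The critical level

**(1.1) Haar theories.** Let $\mathcal V$ be a locally linearly compact $K$-space. Its open linearly compact subspaces will be called *lattices*. For a finite-dimensional $W$ let $\mu(W)$ be the $\mathbb R_{>0}$-torsor of Haar measures on $W$. We also regard such torsors, and their real powers, as complex lines.

A *Haar theory* [Ka1, (2.3)] assigns a torsor $h(U)$ to each lattice, together with transitive isomorphisms $h(U)\otimes\mu(U'/U)\to h(U')$ for $U\subset U'$. The pairs formed by $g\in GL(\mathcal V)$ and a compatible family of isomorphisms $h(U)\to h(gU)$ make up a central extension of $GL(\mathcal V)$ by $\mathbb R_{>0}$. It splits over the stabilizer of a lattice $U$, by the lifts acting trivially on $h(U)$. Over a pro-unipotent algebraic group this splitting does not depend on $U$, and we call it *canonical*.

If a commutative group acts on $\mathcal V$, let $c_{\mathcal V}$ be the commutator pairing of the extension. Haar theories on two summands multiply, and $h$ defines a Haar theory $U^\perp\mapsto h(U)$ on the dual space. Hence

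$$c_{\mathcal V\oplus\mathcal V'}=c_{\mathcal V}c_{\mathcal V'},\qquad c_{\mathcal V^\vee}=c_{\mathcal V},\qquad c_{\mathcal V}=1\ \text{ if the group preserves a lattice}.\tag{1.1.1}$$

**(1.2) The building.** Put $N=n!$ and let $\langle A,B\rangle$ be the constant term of $\mathrm{tr}(AB)$. A point $y$ of the extended building of $G$ is a decreasing real filtration $F^n_{y,\ge s}$ by $K[[t]]$-lattices, in which $t$ has degree $1$. It induces a filtration of $\mathfrak g$, and the annihilator of $\mathfrak g_{y,\ge s}$ is $\mathfrak g_{y,>-s}$. We put $G_y=\mathfrak g_{y,\ge0}^\times$ and $G_{y,>s}=1+\mathfrak g_{y,>s}$. For a subspace $\mathfrak a\subset\mathfrak g$ we write $\mathfrak a_{y,\ge s}=\mathfrak a\cap\mathfrak g_{y,\ge s}$, and we omit $y$ when it is fixed.

A point $y$ of the standard apartment $\mathbb R^n$ defines a grading, in which $t^je_i$ has degree $j+y_i$. We triangulate the building by the walls on which $y_i$ or $y_i-y_j$ lies in $\frac1{2N}\mathbb Z$. The vertices of each simplex are totally ordered by inclusion of filtrations, and $G$ preserves this order.

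**(1.3) Representations.** Let $\widehat G$ be the extension given by a Haar theory on $\mathfrak g$. It comes from the determinantal extension of the loop group through the absolute value of $K$. We use hats for preimages of subgroups, and we lift pro-unipotent subgroups canonically.

A subgroup $P\subset G_y$ is *bounded* if it is the preimage of the $K$-points of an algebraic subgroup of some $G_y/G_{y,>s}$. Let $\mathrm{Sm}(P)$ be the category of representations of $\widehat P$ of critical level which are trivial on some $G_{y,>s}$ and smooth for the $p$-adic topology.

Let $\mathcal R$ be the category of representations of $\widehat G$ of critical level on pro-vector spaces. We use the following properties [GK1, §§2–3].

- The category $\mathcal R$ is abelian. Restriction to a bounded subgroup $P$ is an exact faithful functor to $\mathrm{Pro}\,\mathrm{Sm}(P)$.
- This functor has a right adjoint $I_P$. For $P\subset G_y$ and $\tau\in\mathrm{Sm}(P)$, the smoothly induced representation $\mathrm{Ind}_P^{G_y}\tau$ defines an equivariant sheaf on $G/G_y$. Then $I_P(\tau)$ is the inverse system of its spaces of sections over finite unions of Schubert varieties. For pro-objects one applies this termwise.

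**(1.4) Coinvariants.** Fix a nontrivial character $\psi$ of $K$. Let $\mathfrak h\subset\mathfrak g_{y,>0}$ be a lattice and a Lie subalgebra, and let $H=\exp\mathfrak h$. An element $Y\in\mathfrak g$ orthogonal to $[\mathfrak h,\mathfrak h]$ defines a character $\psi_Y(e^A)=\psi(\langle Y,A\rangle)$ of $H$. We say that a character $\theta$ of $H$ *occurs* in $V$ if the twisted coinvariants $V_{H,\theta}$ are nonzero. The following is standard; see [BZ, §2 and Theorems 6.9, 6.15].

**(1.4.1) Lemma.** *(a) The functor $V\mapsto V_{H,\theta}$ is exact.*

*(b) Let $H'/H$ be a vector group and let $\theta$ be a character of $H'$. If $\theta|_H$ occurs in a smooth representation, then so does $\theta\eta$ for some character $\eta$ of $H'/H$.*

*(c) Let $H$ act algebraically on a totally disconnected space $Z$ carrying an equivariant sheaf. Call $z$ relevant if the fiber at $z$ has nonzero $(H_z,\theta)$-coinvariants. If a closed invariant subset $Z'$ contains all relevant points, then $\Gamma_c(Z)_{H,\theta}=\Gamma_c(Z')_{H,\theta}$.*

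We also need a remark on pro-objects.

**(1.4.2) Lemma.** *Let $\mathcal F,\mathcal F'$ be exact functors on an abelian category such that $\mathcal F'(\tau)=0$ implies $\mathcal F(\tau)=0$. Then the same implication holds for pro-objects.*

*Proof:* By passing to images, every morphism killed by $\mathcal F'$ is killed by $\mathcal F$. A pro-object vanishes if and only if each of its terms receives a zero transition map. Q.E.D.

## §2. Types

**(2.1) Polar matrices.** For $Y\in\mathfrak g$ and $r\ge0$ define $Y_{>r}$ as follows. On the generalized eigenspace of $Y$ with eigenvalue $a\in\overline F$, it acts by the sum of the terms of $a$ with exponent $<-r$. This is a polar element of $\mathfrak g$, and $Y\mapsto Y_{>r}$ commutes with conjugation.

Let $X$ be polar. Then $F[X]=\prod E_i$ is a product of fields, and the centralizer of $X$ is $M=\prod GL_{m_i}(E_i)$. Let $\mathfrak m$ be its Lie algebra. The extended building $\mathcal B_X$ of $M$ consists of the points $y$ whose filtration is split, over $\overline F$, by the eigenspaces of $X$. Equivalently, each nonzero element of $E_i$ has filtration degree at least its valuation. So $\mathcal B_X$ is a subcomplex, and $M$ has finitely many orbits on its simplices. Since eigenvalues of commuting matrices add,

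$$(X+\nu)_{>r}=X_{>r}\qquad\text{for } y\in\mathcal B_X,\ \nu\in\mathfrak m_{y,\ge-r}.\tag{2.1.1}$$

For $\rho>0$ let $\mathfrak g^{[\rho]}$ be the sum of the eigenspaces of $\mathrm{ad}\,X$ whose eigenvalue has valuation $-\rho$. Put $\mathfrak g^{[0]}=\mathfrak m$ and $\mathcal W=\bigoplus_{\rho>0}\mathfrak g^{[\rho]}$. All the $\rho$ which appear lie in $\frac1N\mathbb Z$.

For $y\in\mathcal B_X$ this decomposition is orthogonal and compatible with the filtration. For $\rho>0$, the operator $\mathrm{ad}\,X$ maps $\mathfrak g^{[\rho]}_{\ge s}$ bijectively onto $\mathfrak g^{[\rho]}_{\ge s-\rho}$. Moreover

$$\mathfrak g^{[\rho]}\mathfrak g^{[\rho']}\subset\mathfrak g^{[\max(\rho,\rho')]}\ \ (\rho\ne\rho'),\qquad \mathfrak g^{[\rho]}\mathfrak g^{[\rho]}\subset\bigoplus_{\rho'\le\rho}\mathfrak g^{[\rho']}.\tag{2.1.2}$$

All this is seen in a basis of eigenvectors of $X$. The form $\beta(A,B)=\langle X,[A,B]\rangle$ on $\mathcal W$ is symplectic. The lattices

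$$\mathcal W_y^+=\bigoplus_{\rho>0}\mathfrak g^{[\rho]}_{y,>\rho/2}\ \subset\ \mathcal W_y=\bigoplus_{\rho>0}\mathfrak g^{[\rho]}_{y,\ge\rho/2}$$

are annihilators of each other for $\beta$. Put

$$\mathfrak j_y^+=\mathfrak m_{y,>0}\oplus\mathcal W_y^+,\qquad \mathfrak j_y=\mathfrak m_{y,>0}\oplus\mathcal W_y,\qquad \mathfrak p_y=\mathfrak m_{y,\ge0}\oplus\mathcal W_y .$$

By (2.1.2), $\mathfrak p_y$ is a ring and the other two lattices are ideals in it. We get groups
$$J_y^+=1+\mathfrak j_y^+\ \subset\ J_y=1+\mathfrak j_y\ \subset\ P_y=\mathfrak p_y^\times=M_yJ_y,$$
where $M_y=M\cap G_y$. They depend only on the simplex containing $y$. The character $\psi_X$ of $J_y^+$ is invariant under $P_y$. We write $R_yV=V_{J_y^+,\psi_X}$.

More generally, a *triple* $(y,X,r)$ consists of $r\ge0$, a polar $X$ with $X=X_{>r}$, and $y\in\mathcal B_X$. To it we attach the lattice $\mathfrak j^+(y,X,r)=\mathfrak m_{y,>r}\oplus\mathcal W_y^+$, the corresponding group, and the character $\psi_X$. A triple *occurs* in $V$ if this character does.

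**(2.2) Conjugation into the centralizer.**

**(2.2.1) Lemma.** *Let $(y,X,r)$ be a triple and let $Y\in X+\mathfrak j^+(y,X,r)^\perp$. Then $Y=u(X+\nu)u^{-1}$ with $u\in J_y$ and $\nu\in\mathfrak m_{y,\ge-r}$. The element $u$ can be chosen to depend only on $X$ and $Y$.*

*Proof:* For $w\ge0$ put
$$\mathfrak a_w=\bigoplus_{\rho>0}\mathfrak g^{[\rho]}_{\ge\rho/2+w},\qquad \mathfrak b_w=\bigoplus_{\rho>0}\mathfrak g^{[\rho]}_{\ge-\rho/2+w}.$$
Then $\mathrm{ad}\,X:\mathfrak a_w\to\mathfrak b_w$ is bijective, and $\mathfrak j^+(y,X,r)^\perp=\mathfrak m_{\ge-r}\oplus\mathfrak b_0$. Choose $\delta>0$ smaller than $\rho/2$ and $\rho-r$ for all $\rho>0$ which appear. By (2.1.2),
$$[\mathfrak a_w,\ \mathfrak m_{\ge-r}\oplus\mathfrak b_0]\subset\mathfrak m_{\ge0}\oplus\mathfrak b_{w+\delta}.$$

Suppose that the $\mathcal W$-component $B$ of $Y$ lies in $\mathfrak b_w$. Let $A\in\mathcal W$ be the unique solution of $[X,A]=B$; it lies in $\mathfrak a_w$. Then $e^AYe^{-A}$ satisfies the same hypothesis as $Y$, and its $\mathcal W$-component lies in $\mathfrak b_{w+\delta}$. We iterate. The product of the elements $e^A$ converges in $J_y$, and the procedure does not refer to $y$. Q.E.D.

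**(2.2.2) Corollary.** *For $y,z\in\mathcal B_X$ we have $M\cap P_yP_z=M_yM_z$.*

*Proof:* Let $gg'\in M$ with $g\in P_y$ and $g'\in P_z$. The element $Y=g^{-1}Xg=g'Xg'^{-1}$ satisfies the hypothesis of (2.2.1) with $r=0$, both at $y$ and at $z$. By (2.1.1), $Y=Y_{>0}=uXu^{-1}$ with $u\in J_y\cap J_z$. Hence $gu\in M_y$ and $u^{-1}g'\in M_z$. Q.E.D.

**(2.3) Induced representations.** Let $\mathrm{Sm}_X(P_y)\subset\mathrm{Sm}(P_y)$ consist of the representations on which $J_y^+$ acts by $\psi_X$. We define $\mathcal R_X\subset\mathcal R$ to consist of the subquotients of finite sums of objects $I_{P_y}(\Psi)$, where $y\in\mathcal B_X$ and $\Psi\in\mathrm{Pro}\,\mathrm{Sm}_X(P_y)$.

**(2.3.1) Lemma.** *For $\tau\in\mathrm{Sm}_X(P_y)$, every element of $\mathrm{Ind}_{P_y}^{G_y}\tau$ has compact support modulo $P_y$.*

*Proof:* Let $\overline X$ be the class of $X$ modulo $\mathfrak g_{y,\ge0}$. Its stabilizer in $G_y$ lies in $P_y$, by (2.2.1) and (2.1.1).

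We claim that its orbit is closed. We may take $y$ rational. Over $\overline K((t^{1/m}))$, for suitable $m$, the filtration is defined by a basis of eigenvectors of $X$ of degree zero. The stabilizer of $\overline X$ in $GL_n(\overline K[[t^{1/m}]])$ then contains a maximal torus. So its orbit under this group is Zariski closed [St, 2.13]. The fixed locus of the Galois group $\mu_m$ in that orbit is smooth, and its tangent space at a point $Y$ is spanned by $[\mathfrak g_{y,\ge0},Y]$. Therefore all the $G_y$-orbits of $K$-points in the fixed locus are open, and hence closed.

Now let $\varphi$ be an element of the induced representation. It is invariant under $\exp\Lambda$, where $\Lambda$ is the preimage of a compact open subgroup of some $\mathfrak g_{y,>0}/\mathfrak g_{y,>s}$. If $\varphi(g)\neq0$, then $\psi(\langle gXg^{-1},\cdot\rangle)$ is trivial on $\Lambda\cap g\mathfrak j_y^+g^{-1}$. So $g(X+(\mathfrak j_y^+)^\perp)g^{-1}$ meets the group dual to $\Lambda$, which is compact modulo $\mathfrak g_{y,\ge0}$. By (2.2.1), some element of $gJ_y$ carries $\overline X$ into this compact set. Since the orbit is closed, $g$ lies in a fixed compact set modulo $P_y$. Q.E.D.

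Thus $I_{P_y}(\tau)$ is the inverse system of the spaces $\Gamma_c(Z,\tau)$, where $Z\subset G/P_y$ runs over closed subsets lying over finite unions of Schubert varieties. In particular (1.4.1)(c) applies to it.

**(2.3.2) Proposition.** *Let $gP_y$ be relevant for a triple $(z,X',r)$. Then $X'$ is conjugate to $X_{>r}$. If $r=0$ and $X'=X$, then $g\in J_zMP_y$.*

*Proof:* The characters $\psi_{X'}$ and $\psi_{gXg^{-1}}$ must agree on the intersection of their groups. Hence $X'+\mathfrak j^+(z,X',r)^\perp$ meets $g(X+(\mathfrak j_y^+)^\perp)g^{-1}$. By (2.2.1) a common element has the form
$$u'(X'+\nu')u'^{-1}=gu(X+\nu)(gu)^{-1}.$$
By (2.1.1), $u'^{-1}gu$ conjugates $X_{>r}$ to $X'$. Q.E.D.

Let $\mathcal S(z)\subset\mathrm{Sm}(G_z)$ consist of the representations in which a triple $(y,X',r)$, with group contained in $G_z$, can occur only if $X'$ is conjugate to $X_{>r}$. This subcategory is closed under subquotients. By (2.3.2), every object of $\mathcal R_X$ restricts to an object of $\mathrm{Pro}\,\mathcal S(z)$.

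**(2.4) Lowering the depth.** Let $y\in\mathbb R^n$. Suppose that $Y$ is a finite sum of commuting semisimple matrices, each homogeneous for $y$ of degree $<-r$. Conjugation by the diagonal matrix $t^y$ turns these into constant matrices multiplied by powers of $t$. So $(y,Y,r)$ is a triple. We call such triples *graded*.

**(2.4.1) Lemma.** *There is an integer $N'$, depending only on $n$, with the following property. Suppose that a graded triple $(y,Y,r)$ with $r>0$ occurs in $\tau\in\mathrm{Sm}(G_y)$. Then some graded triple $(y',Y',r')$, with group contained in $G_y$ and with $r'<r$, $r'\in\frac1{N'}\mathbb Z$, occurs in $\tau$.*

*For $\tau\in\mathcal S(y)$, the new triple can be taken from a finite list depending only on $X$ and $(y,Y,r)$.*

*Proof:* In this proof $\mathfrak m$ and $\mathcal W$ refer to $Y$. A subscript without an inequality denotes a homogeneous component.

*Step 1.* By (1.4.1)(b), a character $\psi_{Y+\xi}$ with $\xi\in\mathfrak m_{-r}$ occurs on the group of $\mathcal W_y^+\oplus\mathfrak m_{\ge r}$. The Jordan components $\xi_s,\xi_n$ of $\xi$ also lie in $\mathfrak m_{-r}$. Put $Y'=Y+\xi_s$, and use primes for the objects attached to $Y'$. Then $\mathfrak m=\mathfrak m'\oplus\mathfrak e$, where $\mathfrak e=[\xi_s,\mathfrak m]$, and $\mathrm{ad}\,\xi$ is invertible on $\mathfrak e$.

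*Step 2.* For $r/2<s\le r$ put $\mathfrak h_s=\mathcal W_y^+\oplus\mathfrak m'_{\ge r}\oplus\mathfrak e_{\ge s}$. Its derived algebra lies in $\mathcal W_y^+\oplus\mathfrak m_{>r}$ and is orthogonal to $Y+\xi$. We show by descending induction on $s$ that $\psi_{Y+\xi}$ occurs on $\exp\mathfrak h_s$. The case $s=r$ is Step 1.

For $s<r$, the induction hypothesis and (1.4.1)(b) give a character $\psi_{Y+\xi+\eta}$ with $\eta\in\mathfrak e_{-s}$. Choose $A\in\mathfrak e_{r-s}$ with $[A,\xi]=-\eta$. Then $e^A$ normalizes $\mathfrak h_s$, and it conjugates $Y+\xi+\eta$ into $Y+\xi+\mathfrak m_{>-s}$. This completes the induction. So $\psi_{Y+\xi}$ occurs on the group of
$$\mathfrak h=\mathcal W_y'^{+}\oplus\mathfrak m'_{\ge r}.$$

*Step 3.* Split the filtration of $F^n$ by the kernels of the powers of $\xi_n$, using graded subspaces stable under $F[Y']$. This gives a cocharacter $\lambda$ which preserves the grading, centralizes $Y'$, and has only positive weights on $\xi_n$. After conjugating by a graded element of $G_y$, we may assume that $\lambda$ is diagonal.

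Let $W=\bigoplus_{\rho>0}\mathfrak g'^{[\rho]}_{\rho/2}$. The form $\langle Y+\xi,[\cdot,\cdot]\rangle$ is nondegenerate on $W$ and pairs $W$ trivially with $\mathfrak h$. So the Heisenberg group of $W$ acts on the coinvariants found in Step 2. The sum $W^{>0}$ of the positive weight spaces of $\lambda$ is isotropic. By the Stone–von Neumann theorem, $\psi_{Y+\xi}$ occurs on the group of $\mathfrak h\oplus W^{>0}$.

For small $\varepsilon>0$ put $y'=y+\varepsilon\lambda$ and $r'=r-\varepsilon$. Then $\mathfrak j^+(y',Y',r')\subset\mathfrak h\oplus W^{>0}$. This lattice is orthogonal to $\xi_n$, because $\xi_n\in\mathfrak m'_{y',\ge-r'}$. Hence the graded triple $(y',Y',r')$ occurs.

*Step 4.* In the space of pairs $(y',r')$ consider the hyperplanes on which $y_i'-y_j'$, $r'$ or $y'_i-y'_j-r'$ lies in $\frac1{2N}\mathbb Z$. Modulo the line $\mathbb R(1,\dots,1)$, the faces of this arrangement are bounded. Its vertices have coordinates in $\frac1{N'}\mathbb Z$ for some $N'$ depending only on $n$.

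Along a face, $Y'$ stays graded and $\mathfrak j^+(y',Y',r')$ is constant. On the closure of the face this lattice can only decrease. We replace $(y',r')$ by a vertex of the closure at which $r'$ is minimal. This proves the first assertion.

The face just used is one of the finitely many whose closure contains $(y,r)$, and on it $G_{y'}\subset G_y$. If $\tau\in\mathcal S(y)$, then $Y'$ is conjugate to $X_{>r'}$. The centralizer of $X_{>r'}$ has finitely many orbits on the simplices of its building. So for each face there are finitely many possibilities for $Y'$ up to $G_{y'}$-conjugacy. Q.E.D.

**(2.4.2) Proposition.** *(a) In every nonzero admissible representation, some triple with $r=0$ occurs.*

*(b) If $V\in\mathcal R_X$ and $R_yV=0$ for all $y\in\mathcal B_X$, then $V=0$.*

*Proof:* The triple $(0,0,s)$ corresponds to the trivial character of $G_{0,>s}$, and $V$ is the inverse limit of its coinvariants under these groups.

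(a) Start from such a triple and apply (2.4.1) repeatedly to the ordinary representations $V_{G_{y,>s}}$, with $s$ large. The process ends at $r=0$.

(b) We show by induction on $r\in\frac1{N'}\mathbb Z$ that no graded triple $(y,Y,r)$ occurs in $V$. For $r=0$, either $Y$ is not conjugate to $X$ and we use (2.3.2), or it is and we use the hypothesis. For $r>0$ apply (1.4.2) to the category $\mathcal S(y)$, with $\mathcal F'$ the sum of the coinvariants functors over the finite list of (2.4.1). Q.E.D.

## §3. Systems on the building

**(3.1) Definitions.** Fix a polar $X$. The letter $f$ denotes an open simplex of $\mathcal B_X$. If $f$ is a face of $f'$, then
$$J_f^+\subset J_{f'}^+\subset P_{f'}\subset P_f.$$

**(3.1.1) Definition.** A *system* on $\mathcal B_X$ consists of:

- an object $\Psi_f\in\mathrm{Pro}\,\mathrm{Sm}_X(P_f)$ for each simplex $f$;
- for each face $f$ of $f'$, a $\widehat P_{f'}$-morphism $\Psi_f\to\Psi_{f'}$ which identifies $\Psi_{f'}$ with $(\Psi_f)_{J^+_{f'},\psi_X}$, these morphisms being transitive;
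- an action of $\widehat M$ by isomorphisms $\Psi_f\to\Psi_{mf}$, compatible with the above and extending the given action of each $\widehat M_f$.

A system is *discrete* if all the $\Psi_f$ are ordinary vector spaces.

Every $V\in\mathcal R$ defines a system $RV=(R_fV)$, and the functor $R$ is exact.

**(3.1.2) Theorem.** *The functor $R$ is an equivalence between $\mathcal R_X$ and the category of systems on $\mathcal B_X$. An object $V\in\mathcal R_X$ is admissible if and only if $RV$ is discrete.*

**(3.2) The complex of a system.** For a system $\Psi$ let $C^i$ be the sum of the objects $I_{P_f}(\Psi_f)$ over the $M$-orbits of $i$-simplices. We think of an element of $C^i$ as a function $\varphi(g,f)\in\Psi_f$ of $g\in\widehat G$ and of an $i$-simplex $f$, such that
$$\varphi(gp,f)=p^{-1}\varphi(g,f),\qquad \varphi(gm^{-1},mf)=m\,\varphi(g,f)\qquad(p\in\widehat P_f,\ m\in\widehat M).$$
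The simplicial coboundary makes $C^\bullet$ a complex in $\mathcal R_X$. By Frobenius reciprocity, $L\Psi=H^0(C^\bullet)$ defines a right adjoint to $R$. All the operations below are exact functors of the $\Psi_f$, so they make sense for pro-objects.

**(3.2.1) Proposition.** *For $y\in\mathcal B_X$, evaluation at $(1,y)$ is a quasi-isomorphism $R_yC^\bullet\to\Psi_y$.*

*Proof: The filtration.* Consider the lattices
$$\mathfrak l_f=\mathfrak p_f\oplus F^n_{f,\ge0}\oplus(F^n)^*_{f,\ge0},$$
and put
$$\ell(g,f)=\dim_K\,\mathfrak l_y/(\mathfrak l_y\cap g\,\mathfrak l_f).$$
This function is invariant under $P_y$ on the left, and it does not increase when $f$ is replaced by a face. The subsets $\{\ell\le j\}$ of $G/P_f$ are closed and cofinal among those used in (2.3). Restriction to them gives quotient complexes $C^\bullet_{\le j}$ with inverse limit $C^\bullet$. Let $\mathrm{gr}_j$ be the kernel of $C^\bullet_{\le j}\to C^\bullet_{\le j-1}$. It consists of compactly supported sections on $\{\ell=j\}$.

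The function $\ell$ is a sum of three lower semicontinuous functions, so each of them is locally constant on $\{\ell=j\}$. The first is the dimension of the $P_y$-orbit. Therefore the $P_y$-orbits in $\{\ell=j\}$ are closed.

*The graded pieces.* Choose an apartment $\mathcal A$ of $\mathcal B_X$ containing $y$. Let $\mathcal D\subset\mathcal A$ be a closed chamber for the reflections in the walls of $M$ through $y$. It is a strict fundamental domain for $M_y$ acting on $\mathcal B_X$.

By (2.3.2), every point relevant for $(y,X,0)$ lies in the $P_y$-orbit of some $(1,f)$ with $f\subset\mathcal D$. By (2.2.2), these orbits are distinct. Only finitely many of them have $\ell=j$.

Partition $\mathcal A$ into the level sets $\kappa$ of the function $z\mapsto\mathfrak l_y\cap\mathfrak l_z$. If a simplex and one of its faces have the same value of $\ell(1,\cdot)$, they lie in the same $\kappa$. The group $Q_\kappa=P_y\cap P_f$ is the same for all $f\subset\kappa$.

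The lattice $\mathfrak l_z$, for $z\in\mathcal A$, is spanned by fixed subspaces labelled by affine functions $b$ on $\mathcal A$, namely by those with $b(z)\ge0$. So $\kappa$ is defined by imposing, for each label with $b(y)\ge0$, either $b\ge0$ or $b<0$. It follows that $\kappa$ is convex and bounded. Each affine root of $M$ vanishing at $y$ has constant sign on $\kappa$, so $\kappa$ is either contained in $\mathcal D$ or disjoint from it. By (1.4.1)(c),

$$R_y\,\mathrm{gr}_j=\bigoplus_{\kappa\subset\mathcal D,\ \ell(\kappa)=j}R_y\ \text{c-Ind}_{Q_\kappa}^{P_y}\Big(\bigoplus_{f\subset\kappa}\Psi_f[-\dim f]\Big).\tag{3.2.2}$$

Put $H_\kappa=J_y^+\cap Q_\kappa$. The group $J_y^+$ is normal in $P_y$, with invariant character. So the summand in (3.2.2) is an exact functor of the $(H_\kappa,\psi_X)$-coinvariants of the complex in parentheses.

*The coefficients.* Give $\mathfrak g=\mathfrak m\oplus\mathcal W$ the form which is $\langle\cdot,\cdot\rangle$ on $\mathfrak m$ and $\beta$ on $\mathcal W$. For this form the annihilator of $\mathfrak p_f$ is $\mathfrak j_f^+$. Let $f$ be a face of $f'$, both in $\kappa$. Taking annihilators in $\mathfrak p_y\cap\mathfrak p_f=\mathfrak p_y\cap\mathfrak p_{f'}$ gives $\mathfrak j^+_{f'}\subset\mathfrak j_y^++\mathfrak j_f^+$. Therefore
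$$J^+_{f'}=J_f^+\,(J_y^+\cap J^+_{f'}),$$
and $\Psi_f\to\Psi_{f'}$ becomes an isomorphism on $(H_\kappa,\psi_X)$-coinvariants. Since $\kappa$ is convex, these coinvariants form a constant coefficient system. Our complex computes the compactly supported cohomology of $\kappa$ with these coefficients.

*The cohomology of $\kappa$.* If $y\notin\kappa$, at least one strict inequality is imposed. The non-strict inequalities hold at $y$ and the strict ones fail there. So every ray from $y$ meets $\kappa$ in a half-open interval or not at all. Projecting to the sphere of directions gives $H^\bullet_c(\kappa)=0$. Thus $R_y\,\mathrm{gr}_j$ is acyclic for $j>0$.

For $j=0$ there is one level set. It is compact, convex and contains $y$, and $Q_\kappa=P_y$. Its contribution is $\Psi_y$ in degree zero. Q.E.D.

**(3.3) Proof of Theorem 3.1.2.** By (3.2.1), the counit $RL\to\mathrm{Id}$ is an isomorphism. Hence for $V\in\mathcal R_X$ the kernel and cokernel of $V\to LRV$ are killed by $R$. They vanish by (2.4.2)(b). This proves the equivalence.

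If $V$ is admissible, $RV$ is clearly discrete. Conversely, let $\Psi$ be discrete and $V=L\Psi$. Put $K_j^\bullet=\ker(C^\bullet\to C^\bullet_{\le j})$. Regard the inverse system $W^i=(H^i(K_j^\bullet))_j$ as an object of $\mathrm{Pro}\,\mathrm{Pro}(\mathrm{Vect})$.

It does not depend on the cofinal family of truncations, so $\widehat G$ acts on it. For any point $z$ we can choose $G_z$-stable truncations, by using only the last two summands of $\mathfrak l$, centered at $z$. So $W^i$ comes from $\mathrm{Pro}\,\mathrm{Pro}\,\mathcal S(z)$. The truncations centered at $y\in\mathcal B_X$ show that $R_yW^i=0$, since $R_y\,\mathrm{gr}_j$ is acyclic for $j>0$.

The induction in (2.4.2)(b), with (1.4.2) applied twice, now shows that $W^i$ has zero coinvariants under every $H=G_{0,>s}$. By the long exact cohomology sequence, the constant system $V_H$ is isomorphic in $\mathrm{Pro}\,\mathrm{Pro}(\mathrm{Vect})$ to the system $(H^0(C^\bullet_{\le j})_H)_j$. The terms of the latter are ordinary vector spaces. So $V_H$ is a retract of an ordinary vector space, and is therefore one itself. Q.E.D.

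## §4. Semiinfinite measures and the cancellation of anomalies

**(4.1) Weil theories.** Let $\mathcal W$ be a locally linearly compact symplectic $K$-space. A *Weil theory* on $\mathcal W$ assigns to each isotropic lattice $U$ an irreducible smooth representation $\omega(U)$ of the Heisenberg group of $U^\perp/U$, with central character $\psi$. For $U\subset U'$ it also gives an isomorphism $\omega(U)_{U'/U}\to\omega(U')$ of Heisenberg modules, and these isomorphisms are transitive. Such data need only be given on a cofinal family of small lattices.

**(4.1.1) Example.** Write $\mathcal W=\mathcal V\oplus\mathcal V^\vee$, which is always possible, and choose a Haar theory $h$ on $\mathcal V$. For lattices $U_1\subset U_2$ in $\mathcal V$ put
$$\omega(U_1\oplus U_2^\perp)=\mathrm{Meas}(U_2/U_1)\otimes h(U_2)^{-1},$$
where $\mathrm{Meas}$ denotes locally constant measures with compact support. Coinvariants under translations are given by direct image. Coinvariants under multiplication by characters are given by restriction. So this is a Weil theory. It is exactly the double inverse system which defines the space of semiinfinite measures in [Ka1, (2.3.1)].

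For two Weil theories, the lines of intertwiners $\omega(U)\to\omega'(U)$ are identified with one another along inclusions. Any two isotropic lattices contain a common one. So the two theories are isomorphic, uniquely up to a scalar. We obtain a central extension of $Sp(\mathcal W)$ by $\mathbb C^*$ acting on $\omega$. It has the following properties.

- It is multiplicative in orthogonal sums.
- Over the stabilizer of an isotropic lattice $U$, it is pulled back from the metaplectic $\mathbb C^*$-extension of $Sp(U^\perp/U)$. In particular it splits canonically over pro-unipotent algebraic groups.
- On a commutative subgroup of $GL(\mathcal V)$, its commutator is $c_{\mathcal V}^{-1}$, by (4.1.1).

**(4.2) The extension of $M$.** Choose a Weil theory on the space $(\mathcal W,\beta)$ of (2.1), and a Haar theory $h_M$ on $\mathfrak m$. Put $\omega_f=\omega(\mathcal W_f^+)$. The formula
$$e^A\mapsto(A\bmod\mathfrak j_f^+,\ \langle X,A\rangle)$$
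defines an $M_f$-equivariant homomorphism from $J_f$ to the Heisenberg group of $\mathcal W_f/\mathcal W_f^+$. So $J_f$ acts on $\omega_f$.

For a discrete system $\Psi$ put

$$\Phi_f=\mathrm{Hom}_{J_f}(\omega_f,\Psi_f)\otimes h_M(\mathfrak m_{f,>0})^{1/2}.\tag{4.2.1}$$

By the Stone–von Neumann theorem, $\Psi_f$ is recovered from $\Phi_f$.

The family $(\Phi_f)$ is acted on by a central extension $\widetilde M$ of $M$ by $\mathbb C^*$. Its class is the product of three classes: that of $\widehat G$, taken through $a\mapsto a^{-1/2}$; the inverse of the Weil extension; and that of $h_M$, taken through $a\mapsto a^{1/2}$. Over $M_f$ it is pulled back from a topological extension of $\mathsf M_f=M_f/M_{f,>0}$, where $M_{f,>0}=1+\mathfrak m_{f,>0}$.

**(4.2.2) Theorem.** *The extension $\widetilde M$ has a splitting which is smooth on every $M_f$ and canonical on every $M_{f,>0}$.*

*Proof:* Write $F^n=\bigoplus L_a$, where each $L_a$ is a line over one of the fields $E_i$. Let $T\subset M$ be the diagonal torus. Decompose
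$$\mathfrak g_{ab}=\mathrm{Hom}_F(L_b,L_a)=\mathfrak m_{ab}\oplus\mathcal W_{ab}.$$
The spaces with indices $ab$ and $ba$ are $T$-equivariantly dual. For $\mathcal W$ the duality is given by $\beta$.

We compute the commutator of $\widetilde M$ on $T$. By (1.1.1) and (4.1), a pair $a<b$ contributes
$$c_{\mathfrak g_{ab}}^{-1}\cdot c_{\mathcal W_{ab}}\cdot c_{\mathfrak m_{ab}}=1.$$
This is where the critical level is used.

Now take $a=b$, and let $y$ be in the apartment of $T$. The torus only shifts the filtration of $L_a$, so it preserves the filtration of $\mathfrak g_{aa}$. Hence the two Haar theories contribute nothing. The torus also preserves the isotropic lattice $\mathcal W_{aa}\cap\mathcal W_y^+$. So the Weil theory contributes the commutator of the metaplectic lifts of two commuting elements of a finite-dimensional symplectic group. This commutator is trivial [MVW, Chap. 2, II.5]. Thus $\widetilde M$ is commutative over $T$.

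For an infinite field $E$, the group $H_2(GL_m(E),\mathbb Z)$ is generated by the image of $H_2$ of the diagonal torus [Su, Theorem 3.4]. By the Künneth formula, $\Lambda^2T=H_2(T)\to H_2(M)$ is onto. Since $H^2(M,\mathbb C^*)=\mathrm{Hom}(H_2(M),\mathbb C^*)$, the extension splits as an extension of abstract groups.

It remains to normalize the splitting. Write $E_i=k_i((\varpi_i))$. We may change the splitting by any character of $M^{ab}=\prod E_i^*$. So we can prescribe it on the first diagonal entry of each factor. We take it smooth on $k_i^*$, which is possible because the extension is commutative there and $\mathbb C^*$ is divisible. We take it canonical on $1+\varpi_ik_i[[\varpi_i]]$. Conjugation by permutation matrices gives the same properties for all diagonal entries.

On a root subgroup, the splitting differs from the canonical one by a character $\eta$. Conjugation by a diagonal matrix gives $\eta(2u)=\eta(u)$, so $\eta=1$.

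Let $f$ lie in the apartment of $T$. Then $M_{f,>0}$ is a product of subgroups on which the splitting is now canonical. The big cell of $\mathsf M_f$ is a product of subgroups on which it is continuous. This proves the assertion for $f$. Every simplex is $M$-conjugate to such an $f$. Q.E.D.

**(4.3) Residual systems.** Fix such a splitting. The group $M_{f,>0}$ acts on $\Phi_f$ by $\psi_X$. These characters all extend to one character of $M$, which we now write down. Let $x_i$ be the image of $X$ in $E_i$. Let $\theta_i$ be the character of $E_i^*$ which is trivial on $k_i^*\varpi_i^{\mathbb Z}$, and whose value on a principal unit $u$ is $\psi$ of the constant term of $\mathrm{tr}_{E_i/F}(x_i\log u)$. The required character is $\prod\theta_i\circ\det$. After twisting by its inverse, $\Phi_f$ becomes a smooth representation of the reductive $p$-adic group $\mathsf M_f$.

Let $f$ be a face of $f'$. Then $\mathfrak n=\mathfrak m_{f',>0}/\mathfrak m_{f,>0}$ is the nilradical of a parabolic subalgebra of $\mathrm{Lie}\,\mathsf M_f$, with Levi quotient $\mathrm{Lie}\,\mathsf M_{f'}$. The normalized Jacquet functor is
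$$\mathsf r(\Phi)=\Phi_{\exp\mathfrak n}\otimes\mu(\mathfrak n)^{1/2}.$$

The group $J^+_{f'}$ is generated by $M_{f',>0}$ and $\exp\mathcal W^+_{f'}$. Taking coinvariants under the second replaces $\omega_f$ by $\omega_{f'}$, on which the first acts trivially. Also $h_M(\mathfrak m_{f',>0})=h_M(\mathfrak m_{f,>0})\otimes\mu(\mathfrak n)$. So the face maps of $\Psi$ are the same as isomorphisms $\mathsf r(\Phi_f)\to\Phi_{f'}$. We have proved:

**(4.3.1) Proposition.** *Discrete systems on $\mathcal B_X$ are equivalent to* residual systems*: $M$-equivariant families of smooth representations $\Phi_f$ of the groups $\mathsf M_f$, with transitive isomorphisms $\mathsf r(\Phi_f)\to\Phi_{f'}$.*

Neither $X$ nor any central extension appears in this description.

## §5. Cyclic modules and Calogero–Moser spaces

We treat one factor $M=GL_m(E)$, with $E=k((\varpi))$. For several factors the constructions are applied to each factor, and the resulting algebras are tensored.

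**(5.1) Cyclic form of a residual system.** Let $(\Lambda_j)_{j\in\mathbb Z}$ be the standard complete lattice chain in $E^m$, and let $\pi$ be the monomial matrix with $\pi\Lambda_j=\Lambda_{j+1}$. Then $M=M^0\rtimes\pi^{\mathbb Z}$, where $M^0$ consists of the matrices whose determinant is a unit. The closed standard alcove, multiplied by the central line, is a strict fundamental domain for $M^0$.

Its facets correspond to the nonempty $m$-periodic subsets $\Theta\subset\mathbb Z$. A residual system is constant along each facet. The group $\mathsf M_\Theta$ is the product of the groups $GL_d(k)$ over the gaps $d$ in one period of $\Theta$. Matrix coordinates trivialize all the lines $\mu(\mathfrak n)$, compatibly with $\pi$.

So a residual system is a family $(\Phi_\Theta)$, compatible with Jacquet functors and equivariant under translation of $\Theta$. Every $\Theta$ has a translate containing $0$. The family is therefore determined by one smooth representation $\Phi=\Phi_{m\mathbb Z}$ of $GL_m(k)$, together with isomorphisms

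$$\gamma_d:\mathsf r_{d,m-d}\Phi\to\mathsf r_{m-d,d}\Phi,\qquad 0\le d\le m,\tag{5.1.1}$$

which are equivariant for the exchange of the two blocks. The only conditions are $\gamma_0=1$, and $\gamma_{d+d'}=\gamma_{d'}\gamma_d$ after passing to the blocks $(d,d',m-d-d')$.

**(5.2) Projective generators.** For each class $\sigma$ of irreducible cuspidal representations of $GL_d(k)$ modulo unramified twists, define $\Pi_\sigma$ as follows. Restrict $\sigma$ to the matrices with unit determinant, take an irreducible constituent, and induce it compactly. Let $\times$ denote normalized induction from the parabolic opposite to the one used in $\mathsf r$. For a word $w=\sigma_1\cdots\sigma_j$ put $\Pi_w=\Pi_{\sigma_1}\times\dots\times\Pi_{\sigma_j}$. We use three known results.

1. The $\Pi_w$ are finitely generated projective generators of the Bernstein blocks. The functor $\times$ is left adjoint to $\mathsf r$, compatibly with induction in stages. These results are due to Bernstein; see [Re, Chap. VI].

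2. There are elements $Z\in\mathrm{End}(\Pi_\sigma)$ and $T\in\mathrm{End}(\Pi_\sigma\times\Pi_\sigma)$ whose copies $Z_i$, $T_i$ identify $\mathrm{End}(\Pi_\sigma^{\times e})$ with the affine Hecke algebra $H_e(q_\sigma)$ of $GL_e$ [BuK1, 5.6.6, 7.6.20], [He]. Here $q_\sigma$ is as in (0.2), and the relations include $(T_i-q_\sigma^{1/2})(T_i+q_\sigma^{-1/2})=0$ and $T_iZ_iT_i=Z_{i+1}$.

3. If two blocks have no class $\sigma$ in common, then $\times$ is an equivalence from their product to a single block [BuK2], [Ro]. For $\tau,\tau'$ in these blocks, the geometric lemma identifies the component of $\mathsf r(\tau\times\tau')$ in the block of $\tau'\boxtimes\tau$ with $\tau'\boxtimes\tau$. This gives a natural isomorphism $\tau\times\tau'\to\tau'\times\tau$, the standard intertwining operator. It is multiplicative in each argument [Wa, IV.3].

Let $\mathcal P$ be the monoidal category of words, with $\mathrm{Hom}(w,w')=\mathrm{Hom}(\Pi_w,\Pi_{w'})$. By 1, a smooth representation $\Phi$ is the same as the linear functor $\Phi(w)=\mathrm{Hom}(\Pi_w,\Phi)$ on words of total dimension $m$. Jacquet functors become restriction along concatenation. The data (5.1.1) become isomorphisms

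$$\gamma_{u,v}:\Phi(uv)\to\Phi(vu),\qquad \gamma_{\emptyset,w}=1,\qquad \gamma_{uv,w}=\gamma_{v,wu}\,\gamma_{u,vw},\tag{5.2.1}$$

natural in $u$ and $v$. We call this a *cyclic module* over $\mathcal P$. The notion depends only on the monoidal category $\mathcal P$, graded by dimension.

Let $\mathcal T$ be the monoidal category whose objects are the finitely supported families $\mathbf e=(e_\sigma)$. It has no morphisms between distinct objects, and $\mathrm{End}(\mathbf e)=\bigotimes_\sigma H_{e_\sigma}(q_\sigma)$. Its product is addition of objects and the standard embedding of Hecke algebras.

**(5.2.2) Lemma.** *The monoidal categories $\mathcal T$ and $\mathcal P$ are equivalent.*

*Proof:* Order the classes $\sigma$, and send $\mathbf e$ to the ordered product of the $\Pi_\sigma^{\times e_\sigma}$. By 2 and 3 this is an equivalence of categories. A product of two ordered words is put in order by the operators of 3, each pair of letters which are out of order being exchanged once. This isomorphism is natural. For three words, the two ways of ordering them agree, by multiplicativity and naturality. Q.E.D.

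**(5.3) Double affine Hecke algebras.** Let $\mathbb H_e(q)$ be generated by $H_e(q)$ and an invertible element $\pi$, subject to
$$\pi Z_i\pi^{-1}=Z_{i+1}\ \ (i<e),\qquad \pi Z_e\pi^{-1}=Z_1,$$
$$\pi T_i\pi^{-1}=T_{i+1}\ \ (i<e-1),\qquad \pi^2T_{e-1}\pi^{-2}=T_1.$$
This is Cherednik's algebra for $GL_e$ with quantum parameter equal to $1$. It has an anti-involution fixing the $Z_i$ and $T_i$ and inverting $\pi$, so left and right modules need not be distinguished.

**(5.3.1) Proposition.** *A cyclic module over $\mathcal T$ is the same as a family of modules $\Phi(\mathbf e)$ over the algebras $\bigotimes_\sigma\mathbb H_{e_\sigma}(q_\sigma)$.*

*Proof:* The maps $\gamma_{\mathbf a,\mathbf e-\mathbf a}$ are automorphisms of $\Phi(\mathbf e)$. By (5.2.1) they have the form $\prod\pi_\sigma^{a_\sigma}$ for commuting operators $\pi_\sigma$.

Naturality says two things. First, $\pi_\sigma$ commutes with the Hecke algebras of the other classes. Second, for $0\le a\le e=e_\sigma$, conjugation by $\pi_\sigma^a$ exchanges the two factors of $H_a\otimes H_{e-a}$. The cases $a=1,2$ give the displayed relations, for $\pi_\sigma$ or its inverse according to the side of the action. These relations imply the other cases. Q.E.D.

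We now quote Oblomkov's theorem [Ob, §§5–6].

**(5.3.2) Theorem.** *Suppose that $q$ is not a root of unity. Then the center of $\mathbb H_e(q)$ is the ring of functions on $CM_e(q)$, and $\mathbb H_e(q)$ is the endomorphism algebra of a vector bundle of rank $e!$ on this variety.*

**(5.4) Proof of Theorem 0.2.2.** By (3.1.2) and (4.3.1), the admissible objects of $\mathcal R_X$ are equivalent to residual systems. By (5.1), (5.2.2) and (5.3.1), these are equivalent to families of modules over the algebras $\bigotimes_{\mathfrak s}\mathbb H_{e_{\mathfrak s}}(q_{\mathfrak s})$, indexed as in (0.2.1). Since $q_{\mathfrak s}>1$, Theorem 5.3.2 gives (b).

Let $V$ be irreducible and admissible. By (2.4.2)(a), $R_yV\ne0$ for some $X$ and $y$. The resulting morphism $V\to I_{P_y}(R_yV)$ is nonzero, hence injective. So $V\in\mathcal R_X$. By (2.3.2), $V$ does not belong to $\mathcal R_{X'}$ unless $X'$ is conjugate to $X$. This proves (a).

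Such a $V$ corresponds to a simple quasi-coherent sheaf, that is, to a point of $\mathcal Z_X$. Conversely, a point gives a simple discrete system whose terms have finite length. A pro-subobject of an object of finite length is an ordinary subobject. So the system is simple among all systems. By (3.1.2), the corresponding representation is admissible and irreducible in $\mathcal R$. This proves (c). Q.E.D.

**(5.4.1) Corollary.** *The center of the category of admissible objects of $\mathcal R_X$ is the ring of regular functions on $\mathcal Z_X$. Let $V$ be an irreducible object, corresponding to a point of $\prod CM_{e_{\mathfrak s}}(q_{\mathfrak s})$. Then:*

*(a) $V$ is determined by the character through which the center acts on it.*

*(b) The algebra $\mathrm{Ext}^\bullet(V,V)$, computed in this category, is an exterior algebra on $2\sum e_{\mathfrak s}$ generators.*

*(c) The nonzero multiplicity spaces $\Phi(w)$ of $V$ have dimension $\prod e_{\mathfrak s}!$.*

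*Proof:* This follows from (0.2.2)(b), the smoothness of $\mathcal Z_X$, and (5.3.2). Q.E.D.

**(5.4.2) Examples.** (a) For $n=1$ we recover the characters of $F^*$. The color records the restriction to the principal units of $F$ and to the units of $K$. The point of $CM_1=(\mathbb C^*)^2$ records the values on a uniformizer of $K$ and on $t$.

(b) For $n=2$ there are three kinds of components. A color with $d_{\mathfrak s}[F(x):F]=2$ gives a torus $(\mathbb C^*)^2$. Two distinct colors with $d_{\mathfrak s}[F(x):F]=1$ give $(\mathbb C^*)^4$. One such color taken twice gives the fourfold $CM_2(q_K)$.

(c) Admissibility cannot be omitted, even for $n=1$. Let a uniformizer of $K$ act on the pro-vector space $\mathbb C((z))$ by $1+z$, let $t$ act by $z$, and let the units of $K$ and the principal units of $F$ act trivially. The proper open subspaces stable under $K^*$ are the $z^j\mathbb C[[z]]$, and $t^{\mathbb Z}$ permutes them transitively. So this representation is irreducible, and it is not admissible.
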